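\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\E}{\mathbb E}
\newcommand{\Eb}{\overline{\mathbb E}}
\newcommand{\Pb}{\overline{\mathbb P}}
\newcommand{\Et}{\widetilde{\mathbb E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathscr E}
\newcommand{\cD}{\mathscr D}
\newcommand{\cR}{\mathscr R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
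\newcommand{\diver}{\operatorname{div}}

\title{Quantitative derivation of the three-dimensional Stokes--Oldroyd-B system from Brownian dumbbells in a viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ Hookean dumbbells in a three-dimensional periodic Stokes fluid. Each consists of two rigid no-slip spheres of radius $R$, joined by a spring of thermal length $L$. The spheres are Brownian, obey an excluded-volume constraint, and interact through the exact many-body mobility matrix. We take $NRL^2$ of order one, so that the elastic stress and the relaxation time are both of order one, and $L=N^{-\gamma}$ with $0<\gamma<1/32$. For well-prepared data, which include thermal equilibrium, we prove convergence to the Stokes--Oldroyd-B system on every time interval on which that system has a smooth solution. The marginals converge at order $O(L^2)$ in $L^1$. The fluid velocity and the empirical stress converge at the same order outside an event of probability $O(L^2)$. The proof is a relative-energy argument based on a Stokes restriction operator and a capacity residual in the dual energy norm. It is closed by truncating the relative entropy and by a virial estimate for close encounters. The boundary layers around the spheres carry a viscous dissipation of order one, which converges to the relaxation term in the Oldroyd-B free-energy balance.
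\end{abstract}

\section{Introduction}

Let $\T=\R^3/\mathbb Z^3$. A dumbbell is described by $z=(x,q)\in\T\times\R^3$, and its two beads are the balls of radius $R$ centered at $x\pm Lq/2$. For a configuration $Z=(z_1,\dots,z_N)$, we label the beads by $a=(i,\pm)$ and write
\[
 X_a=x_i\pm\tfrac L2q_i,\qquad B_a=B(X_a,R),\qquad
 \nabla_a=\tfrac12\nabla_{x_i}\pm L^{-1}\nabla_{q_i}.
\]
Thus $\nabla_a$ moves the bead $a$ and no other. The microscopic model is the many-body Smoluchowski equation of polymer kinetic theory \cite{BCAH,DE} for the law $F_N(t,Z)$ of the configuration:
\begin{equation}\label{micro}
\left\{
\begin{aligned}
 &\partial_tF_N+\sum_a\nabla_a\cdot\bigl(F_N\,u_N(X_a)\bigr)=0,\qquad
 g_a=-\frac\alpha N\nabla_a\Bigl(\log F_N+\frac12\sum_i|q_i|^2\Bigr),\\
 &-\Delta u_N+\nabla p_N=f,\qquad \diver u_N=0\qquad\text{in }\T\setminus\textstyle\bigcup_aB_a,\\
 &u_N\text{ is a rigid motion in each }B_a.
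\end{aligned}
\right.
\end{equation}
Here $u_N=u_N(t,Z;\cdot)$ is the fluid velocity, $f$ is a body force, $\alpha/N$ is the thermal energy, and $g_a$ is the sum of the Brownian and spring forces on $B_a$. The rigid motions are determined by the balance of forces and torques; see \eqref{stokes}. The springs do not obstruct the fluid or each other. The centers of the beads are kept at distance larger than $\sigma R$, with $\sigma>2$ fixed, by a no-flux condition. This is the excluded-annulus description of steric repulsion \cite{BM}.

The elastic modulus of the suspension is $\alpha$. By Stokes' law, the relaxation time of one dumbbell is $\lambda=3\pi NRL^2/(2\alpha)$. We fix $\alpha,\lambda>0$ and set
\begin{equation}\label{scaling}
 L=N^{-\gamma},\qquad R=\frac{2\alpha\lambda}{3\pi NL^2},\qquad 0<\gamma<\frac1{32}.
\end{equation}
A cube of side $L$ contains about $NL^3$ beads of relative radius $R/L$. The product of these numbers is of order one. At the scale of a spring, the beads therefore form a perforation of critical Stokes capacity in the sense of Allaire \cite{Allaire}.

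The expected limit is Oldroyd's model B \cite{Oldroyd} in creeping flow:
\begin{equation}\label{OB}
\left\{
\begin{aligned}
 &-\Delta u+\nabla p=f+\alpha\diver A,\qquad \diver u=0,\\
 &\partial_tA+u\cdot\nabla A-(\nabla u)A-A(\nabla u)^{\mathrm T}=-\lambda^{-1}(A-I),
\end{aligned}
\right.
\end{equation}
where $(\nabla u)_{jk}=\partial_ku_j$ and $A$ is the conformation tensor. The textbook derivation assumes that the dumbbells move independently in the averaged flow. The problem is to justify this when their stress changes the flow at order one.

The closest rigorous result is that of H\"ofer, Leocata and Mecherbet \cite{HLM}. They obtain the viscoelastic stress of Brownian rigid particles in a model where the centers are frozen and the orientations do not interact hydrodynamically. For non-Brownian particles, Duerinckx \cite{Duerinckx} derives Doi-type models as expansions at small volume fraction, and \cite{HMS24} shows that a mean-field description of the orientations can fail. Sedimenting spheres are treated in \cite{Hoefer18,Mecherbet}, and inertial spheres with monokinetic data in \cite{HMS25}. The stochastic particle approximations in \cite{JLL,GOPR} prescribe the coupling to the fluid instead of imposing boundary conditions on the particles. The passage from the kinetic dumbbell equation to the Oldroyd-B model is studied in \cite{BS}. We know of no earlier derivation of \eqref{OB}, in any scaling regime, from moving Brownian particles with resolved hydrodynamic interactions. This paper gives one in the regime \eqref{scaling}.

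The starting point is the method used by Pan and Wang \cite{PW} for fixed periodic holes of critical size; see also \cite{Allaire,DGR,Hoefer23}. One adds truncated Stokes correctors to a regular effective solution, bounds the capacity residual in the dual energy norm, and absorbs it in a relative-energy inequality. We do this for each configuration $Z$. The role of the relative energy is played by a relative entropy, as in \cite{Yau,JW}.

Three new difficulties arise. First, the squared residual is quadratic in the local stress and is not controlled by the entropy. We truncate the entropy at a level which allows all sufficiently unlikely configurations to be discarded. An expansion of high order, in the manner of \cite{Caflisch}, keeps the error below that level. Second, the comparison velocity violates the no-flux condition. We integrate by parts only along coordinate lines on which a bead meets no other bead. Third, dense clusters of beads are much more mobile than single beads. We control them by the dissipation, using a one-dimensional vector field that separates all beads in contact. This last step is modeled on interaction virial identities \cite{PV} and on the use of Fisher information in \cite{FHM}.

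\paragraph{Organization of the paper.} Section~\ref{sec:setting} contains the definitions and the main theorem. Section~\ref{sec:restriction} constructs the restriction operator, and Section~\ref{sec:apriori} proves the probabilistic estimates. The theorem is proved in Section~\ref{sec:relative}, and the dissipation is identified in Section~\ref{sec:dissipation}. The appendices construct the comparison fields and the microscopic solutions.

\section{Problem formulation and main result}\label{sec:setting}

Let $f\in C^\infty([0,T]\times\T;\R^3)$ have zero spatial mean. The configuration space is
\[
 \Omega_N=\{Z\in(\T\times\R^3)^N:\ |X_a-X_b|>\sigma R\text{ for all }a\ne b\}.
\]
Let $\cH$ be the space of solenoidal fields in $H^1(\T;\R^3)$ with zero mean, normed by $\|\nabla\phi\|_2$. For $Z\in\Omega_N$, let $\cV(Z)$ be the subspace of fields that are rigid in every $B_a$. Given forces $g=(g_a)\in\R^{6N}$, define $u[g]\in\cV(Z)$ by
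\begin{equation}\label{stokes}
 \int_{\T}\nabla u[g]:\nabla\phi=\int_{\T}f\cdot\phi+\sum_ag_a\cdot\phi(X_a)
 \qquad\text{for all }\phi\in\cV(Z).
\end{equation}
On $\cH$ the left-hand side equals the usual viscous form with symmetric gradients. Hence \eqref{stokes} is the Stokes problem with freely rotating no-slip spheres. As usual on the torus, a mean pressure gradient balances the total force.

The bead velocities are $V[g]=(u[g](X_a))_a=Mg+V[0]$, which defines the symmetric mobility matrix $M=M(Z)$. From \eqref{stokes},
\begin{equation}\label{duality}
 g\cdot Mg=\|\nabla(u[g]-u[0])\|_2^2,\qquad
 \Bigl|\sum_ag_a\cdot\phi(X_a)\Bigr|\le(g\cdot Mg)^{1/2}\|\nabla\phi\|_2
 \quad(\phi\in\cV(Z)).
\end{equation}
Put $\mu(q)=(2\pi)^{-3/2}e^{-|q|^2/2}$, $\mu_N=\mu^{\otimes N}$ and $\nabla_X=(\nabla_a)_a$. The components of $\nabla_a$ are denoted by $\partial_{a,k}$.

\begin{definition}[Weak solution]\label{def:weak}
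A weak solution of \eqref{micro} is a family of probability densities $F_N=G\mu_N$ on $\Omega_N$, extended by zero, with
\[
 G\in C([0,T];L^2(\Omega_N,\mu_N))\cap L^2(0,T;H^1(\Omega_N,\mu_N)),
\]
such that, for every $\Phi\in H^1(\Omega_N,\mu_N)$,
\begin{equation}\label{weak}
 \frac{d}{dt}\int_{\Omega_N}G\Phi\,\mu_N
 =\int_{\Omega_N}\Bigl(GV[0]-\frac\alpha NM\nabla_XG\Bigr)\cdot\nabla_X\Phi\,\mu_N
 \quad\text{in }\mathcal D'(0,T).
\end{equation}
On $\{G>0\}$ we set $g=-(\alpha/N)\nabla_X\log G$ and $u_N=u[g]$.
\end{definition}

We write $\mathbb P_t$ and $\E_t$ for probability and expectation under $F_N(t)$, and $F_N^{(n)}$ for the law of $(z_1,\dots,z_n)$.

\begin{assumption}[Regular effective solution]\label{ass}
The pair $(u,A)$ is a $C^\infty$ solution of \eqref{OB} on $[0,T]\times\T$, the field $u$ has zero mean, and $A$ is symmetric and positive definite.
\end{assumption}

The map from $A$ to $\nabla u$ has order zero, so smooth positive definite data generate such a solution for some $T>0$ by the usual energy method; see \cite{KMT}. No smallness is assumed. The associated one-dumbbell density is
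\[
 \psi(t,x,q)=\bigl((2\pi)^3\det A(t,x)\bigr)^{-1/2}\exp\bigl(-\tfrac12q\cdot A(t,x)^{-1}q\bigr).
\]

\begin{theorem}[Quantitative derivation of the Stokes--Oldroyd-B system]\label{thm:main}
Assume \eqref{scaling}, $\sigma>2$ and Assumption~\ref{ass}. Let $F_N$ be a weak solution whose initial value is symmetric in $z_1,\dots,z_N$ and satisfies
\begin{equation}\label{data}
 \frac1N\int F_N(0)\log\frac{F_N(0)}{\psi(0)^{\otimes N}}\le C_0L^{18}.
\end{equation}
There are $C$ and $N_0$ such that the following holds for $N\ge N_0$. For $1\le n\le N$,
\begin{equation}\label{chaos}
 \sup_{0\le t\le T}\|F_N^{(n)}(t)-\psi(t)^{\otimes n}\|_{L^1}\le CnL^2.
\end{equation}
Moreover, there are sets $\cO_t\subset\Omega_N$ with $\mathbb P_t(\cO_t)\ge1-CL^2$ such that
\begin{equation}\label{velocity}
 \Bigl(\int_0^T\E_t\bigl[\one_{\cO_t}\|u_N-u\|_{L^2(\T)}^2\bigr]\,dt\Bigr)^{1/2}\le CL^2
\end{equation}
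and, for every $t\in[0,T]$ and every bounded measurable $\varphi:\T\to\R$,
\begin{equation}\label{stress}
 \E_t\Bigl[\one_{\cO_t}\Bigl|\frac1N\sum_i\varphi(x_i)\,q_i\otimes q_i-\int_{\T}\varphi A(t)\Bigr|\Bigr]
 \le CL^2\|\varphi\|_\infty.
\end{equation}
\end{theorem}

\begin{remark}[Well-prepared data, scope and constants]
Under $\psi(0)^{\otimes N}$, the complement of $\Omega_N$ has probability at most $CN^2R^3+CN(R/L)^3=o(1)$. Conditioning $\psi(0)^{\otimes N}$ on $\Omega_N\cap\{\max_i|q_i|\le N\}$ therefore gives data with $G(0)$ bounded and with the left-hand side of \eqref{data} equal to $o(1/N)$. If $A(0)=I$, the Gibbs state proportional to $\one_{\Omega_N}\mu_N$ is also admissible. The theorem thus covers a suspension in equilibrium which is set in motion by an arbitrary smooth force.

The beads are small compared with the springs for all $\gamma<1/3$. We do not reach that range, and $1/32$ is not optimized. Fluid inertia, nonlinear springs and the case $\sigma=2$ are not treated. Throughout, $N$ is large, and constants may depend on $\alpha,\lambda,\sigma,\gamma,C_0,T,f,u,A$ but not on $N$, $t$ or $Z$.
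\end{remark}

The next two propositions are proved in the appendices.

\begin{proposition}[Global microscopic existence]\label{prop:existence}
For every probability density $G_0\mu_N$ on $\Omega_N$ with $G_0\in L^2(\Omega_N,\mu_N)$, there is a unique weak solution with this initial value. It is symmetric if $G_0$ is.
\end{proposition}

We fix three auxiliary parameters:
\begin{equation}\label{parameters}
 \Lambda=\log N,\qquad \ell=L^{12},\qquad m=NL^{16}.
\end{equation}
By \eqref{scaling}, we have $NR\asymp L^{-2}$, $\Lambda^2/N\le CL^{32}$, $\sigma R\le\ell^2$ and $m\ge N^{1/2}$. Both $e^{-c\Lambda^2}$ and $e^{-m}$ are smaller than any power of $1/N$.

For a single dumbbell, write $X_\pm=x\pm Lq/2$ and $\nabla_\pm=\frac12\nabla_x\pm L^{-1}\nabla_q$. The stress generated by a density $\Psi(x,q)$ is
\[
 \tau_L[\Psi](x)=\alpha\int_{\R^3}\int_{-1/2}^{1/2}q\otimes q\,\Psi(x-sLq,q)\,ds\,dq.
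\]

\begin{proposition}[Comparison fields]\label{prop:comparison}
There are smooth functions $\bar u(t,x)$ and $\bar\theta(t,x,q)$ with the following properties. For each $t$, one has $\bar u(t)\in\cH$, the function $\bar\psi=e^{\bar\theta}\mu$ is a probability density, and $\bar\theta$ depends only on $t$ for $|q|\ge2\Lambda$. Furthermore,
\begin{gather}
 \|\bar u-u\|_{W^{1,\infty}(\T)}\le CL^2,\qquad
 \bar\psi+|\nabla_x\bar\psi|+L^{-2}|\bar\psi-\psi|\le Ce^{-c|q|^2},\label{cmp1}\\
 |\nabla_x^j\nabla_q^k\bar\theta|\le C(1+|q|)^{2-k}\qquad(1\le j+k\le2),\label{cmp2}\\
 |\nabla_q\bar\theta-(I-A^{-1})q|\le CL^2(1+|q|)^C\qquad(|q|\le\Lambda).\label{cmp3}
\end{gather}
Set
\[
 \bar v_\pm=\bar u(X_\pm)-\frac{L^2}{4\lambda}\nabla_\pm\bar\theta,\qquad
 r=\frac1{\bar\psi}\Bigl(\partial_t\bar\psi+\sum_\pm\nabla_\pm\cdot(\bar\psi\bar v_\pm)\Bigr),\qquad
 \bar\tau=\tau_L[\bar\psi].
\]
Then
\begin{gather}
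 |r|+\bigl|\log(\psi(0)/\bar\psi(0))\bigr|\le CL^{18}+C|q|^2\one_{|q|>\Lambda},\label{cmp4}\\
 \Bigl|\int_{\T}\bigl((\nabla\bar u+\bar\tau):\nabla\phi-f\cdot\phi\bigr)\Bigr|\le CL^{18}\|\nabla\phi\|_2
 \qquad(\phi\in\cH).\label{cmp5}
\end{gather}
\end{proposition}

Let $\bar F=\bar\psi^{\otimes N}$ on the whole of $(\T\times\R^3)^N$, with probability $\Pb$ and expectation $\Eb$. For $a=(i,\pm)$, put $\bar g_a=-(\alpha/N)\nabla_\pm\bar\theta(z_i)$ and $\bar v_a=\bar v_\pm(z_i)$. By \eqref{scaling} and \eqref{cmp2},
\begin{equation}\label{basic}
\begin{gathered}
 \bar v_a=\bar u(X_a)+\frac{\bar g_a}{6\pi R},\qquad |\bar g_a|\le\frac{C\Lambda}{NL},\\
 |\bar v_a|+|\nabla_a\bar v_a|\le C,\qquad |\nabla_a\log\bar F|\le\frac{C(\Lambda+|q_i|)}L.
\end{gathered}
\end{equation}

We now define the relative energy. Let $\Gamma(s)=s\log s-s+1$, and let $\Gamma_m$ be the convex $C^1$ function on $(0,\infty)$ equal to $\Gamma$ for $s\le e^m$ and to $ms-e^m+1$ for $s\ge e^m$. Both take the value $1$ at $s=0$. Set
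\[
 h=F_N/\bar F,\qquad \tilde h=\min(h,e^m),\qquad \tilde F=\tilde h\bar F,\qquad \Et Y=\int Y\tilde F.
\]
The density $\tilde F$ vanishes outside $\Omega_N$ and has mass at most one. The truncated relative free energy and its dissipation are
\begin{equation}\label{energy}
 \cE(t)=\frac\alpha N\,\Eb\,\Gamma_m(h),\qquad
 \cD(t)=\Et[y\cdot My],\qquad y=\frac\alpha N\nabla_X\log\tilde h.
\end{equation}
Gradients of $h$, $\tilde h$ and $\tilde F$ are always taken inside $\Omega_N$.

\section{Solenoidal restriction and the capacity residual}\label{sec:restriction}

Let $\phi^{[\rho]}(x)$ denote the average of $\phi$ over $\partial B(x,\rho)$. The first lemma is the analogue, for one sphere, of the cell-capacity estimate of \cite[Section~3]{PW}.

\begin{lemma}[Truncated Stokes corrector]\label{lem:cell}
Let $\rho\ge\sigma R/2$ and $\xi\in\R^3$. There is a solenoidal $w\in H_0^1(B(0,\rho))$, equal to $\xi/(6\pi R)$ on $B(0,R)$, such that
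\begin{equation}\label{cell}
 \Bigl|\int\nabla w:\nabla\phi-\xi\cdot\bigl(\phi(0)-\phi^{[\rho]}(0)\bigr)\Bigr|
 \le C|\xi|\rho^{-1/2}\|\nabla\phi\|_{L^2(B(0,\rho))}
\end{equation}
for every solenoidal $\phi\in H^1(B(0,\rho))$ which is rigid on $B(0,R)$. Moreover,
\begin{equation}\label{cellenergy}
 \|w\|_2\le C|\xi|\rho^{1/2},\qquad
 \Bigl|\|\nabla w\|_2-\frac{|\xi|}{\sqrt{6\pi R}}\Bigr|\le C|\xi|\rho^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $(U,P)$ be the decaying Stokes flow in $\R^3$ generated by the force $\xi$, spread uniformly on $\partial B(0,R)$. This is Stokes' solution for a translating sphere. Thus $U=\xi/(6\pi R)$ in the ball, while outside it
\[
 |U|\le C|\xi||x|^{-1},\qquad |\nabla U|+|P|\le C|\xi||x|^{-2}.
\]
Take a cutoff $\chi$ supported in $B(0,\rho)$, equal to one on $B(0,2\rho/\sigma)$, with $|\nabla\chi|\le C/\rho$. The function $\nabla\chi\cdot U=\diver(\chi U)$ has zero integral. Set $w=\chi U-\mathscr B(\nabla\chi\cdot U)$, where $\mathscr B$ is the Bogovski\u\i\ operator of the annulus $\{2\rho/\sigma<|x|<\rho\}$ \cite[Chapter~III]{Galdi}. Scale invariance gives the $L^2$ bound in \eqref{cellenergy} and
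\[
 \|\nabla(w-U)\|_{L^2(B(0,\rho))}\le C|\xi|\rho^{-1/2}.
\]

The average of a rigid field over $\partial B(0,R)$ is its value at the center. Testing the Stokes equation on $B(0,\rho)$ by $\phi-\phi^{[\rho]}(0)$ therefore gives
\[
 \int_{B(0,\rho)}\nabla U:\nabla\phi
 =\xi\cdot\bigl(\phi(0)-\phi^{[\rho]}(0)\bigr)
 +\int_{\partial B(0,\rho)}(\nabla U-PI)n\cdot\bigl(\phi-\phi^{[\rho]}(0)\bigr).
\]
In $L^2(\partial B(0,\rho))$, the first factor in the last integral is bounded by $C|\xi|/\rho$. The second is bounded by $C\rho^{1/2}\|\nabla\phi\|_2$, by the trace and Poincar\'e inequalities. This proves \eqref{cell}. The choice $\phi=w$ gives the second estimate in \eqref{cellenergy}.
\end{proof}

For many beads, the error depends on the short-range interaction
\[
 S(Z)=\frac1{N^2}\sum_{a\ne b}\frac{\one_{|X_a-X_b|\le2\ell}}{|X_a-X_b|}.
\]

\begin{proposition}[Restriction operator]\label{prop:restriction}
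Let $Z\in\Omega_N$, $v\in\cH\cap W^{1,\infty}$ and $g\in\R^{6N}$. Define $\delta\ge0$ by
\[
 \delta^2=NR^3\|\nabla v\|_\infty^2+\max_a|g_a|^2\,\bigl(N/\ell+N^2S(Z)\bigr).
\]
There is $\cR(v,g)\in\cV(Z)$, equal to $v(X_a)+g_a/(6\pi R)$ on $B_a$, such that
\begin{equation}\label{res1}
 \|\cR(v,g)-v\|_2+\Bigl|\|\nabla(\cR(v,g)-v)\|_2-\frac{|g|}{\sqrt{6\pi R}}\Bigr|\le C\delta
\end{equation}
and, for all $\phi\in\cV(Z)$,
\begin{equation}\label{res2}
 \Bigl|\int\nabla(\cR(v,g)-v):\nabla\phi-\sum_ag_a\cdot\bigl(\phi-\phi^{[\ell]}\bigr)(X_a)\Bigr|
 \le C\delta\|\nabla\phi\|_2.
\end{equation}
In addition, for every $V\in\R^{6N}$ there is $\phi_V\in\cV(Z)$ with
\begin{equation}\label{extension}
 \phi_V(X_a)=V_a,\qquad \|\nabla\phi_V\|_2^2\le CR|V|^2,
\end{equation}
and consequently $M\ge cR^{-1}I$.
\end{proposition}

\begin{proof}
Let $\rho_a=\min(\ell,\frac12\min_{b\ne a}|X_a-X_b|)$. Then $\rho_a\ge\sigma R/2$, the balls $B(X_a,\rho_a)$ are disjoint, and
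\begin{equation}\label{radii}
 \sum_a\rho_a^{-1}\le2N/\ell+2N^2S.
\end{equation}
Let $w_a$ be the corrector of Lemma~\ref{lem:cell} with center $X_a$, radius $\rho_a$ and force $g_a$. Apply the same cutoff construction to the solenoidal field $v(X_a)-v$ on $B(X_a,\sigma R/2)$. This gives a solenoidal $w_a'\in H_0^1(B(X_a,\sigma R/2))$, equal to $v(X_a)-v$ on $B_a$, with $\|\nabla w_a'\|_2^2\le CR^3\|\nabla v\|_\infty^2$. Solenoidal fields supported in a ball have zero mean. Hence
\[
 \cR(v,g)=v+\sum_a(w_a+w_a')
\]
belongs to $\cV(Z)$ and has the required values on the beads. Estimate \eqref{res1} follows from \eqref{cellenergy}, \eqref{radii} and disjointness.

Summing \eqref{cell} gives \eqref{res2} with $\phi^{[\rho_a]}$ in place of $\phi^{[\ell]}$. To change the radius, use
\[
 |\phi^{[\rho_a]}(X_a)-\phi^{[\ell]}(X_a)|\le\int k_a|\nabla\phi|,\qquad
 k_a(x)=\frac{\one_{\rho_a<|x-X_a|<\ell}}{4\pi|x-X_a|^2}.
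\]
We have $\int k_a^2\le C/\rho_a$. For $a\ne b$, the integral $\int k_ak_b$ is at most $C/|X_a-X_b|$ and vanishes if $|X_a-X_b|>2\ell$. Thus $\|\sum_ak_a\|_2^2\le C(N/\ell+N^2S)$, and \eqref{res2} follows.

Finally, $\phi_V=\cR(0,6\pi RV)$ satisfies \eqref{extension} by \eqref{cellenergy} and $\rho_a\ge R$. Taking $\phi=\phi_g$ in \eqref{duality} gives the lower bound for $M$.
\end{proof}

We apply this with $\bar U=\cR(\bar u,\bar g)$. Define $\xi_z\in\cH^*$ and the force fluctuation $W$ by
\[
 \xi_z(\phi)=-\alpha\sum_\pm\nabla_\pm\bar\theta(z)\cdot\phi^{[\ell]}(X_\pm),\qquad
 W(Z)=\Bigl\|\frac1N\sum_i\xi_{z_i}-\int\xi_z\bar\psi\,dz\Bigr\|_{\cH^*}.
\]
For $(v,g)=(\bar u,\bar g)$, the bounds \eqref{parameters} and \eqref{basic} give
\begin{equation}\label{delta}
 \delta^2\le C\Bigl(NR^3+\frac{\Lambda^2}{NL^{14}}+\frac{\Lambda^2}{L^2}S\Bigr)\le C(L^{18}+L^{-4}S).
\end{equation}

\begin{lemma}[Capacity residual]\label{lem:residual}
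For every $Z\in\Omega_N$,
\[
 \|\nabla(u[\bar g]-\bar U)\|_2^2\le C\bigl(W^2+L^{-4}S+L^{18}\bigr).
\]
\end{lemma}

\begin{proof}
We have $\bar\psi\nabla_\pm\bar\theta=\nabla_\pm\bar\psi\pm L^{-1}q\bar\psi$. Since $\phi^{[\ell]}$ is solenoidal, integration by parts gives Kramers' formula
\[
 \int\xi_z(\phi)\bar\psi\,dz
 =-\frac\alpha L\int q\cdot\bigl(\phi^{[\ell]}(X_+)-\phi^{[\ell]}(X_-)\bigr)\bar\psi\,dz
 =-\int_{\T}\bar\tau^{[\ell]}:\nabla\phi.
\]
Let $\phi\in\cV(Z)$ with $\|\nabla\phi\|_2=1$. By \eqref{stokes}, \eqref{res2} and \eqref{cmp5},
\begin{align*}
 \int\nabla(\bar U-u[\bar g]):\nabla\phi
 &=-\int\bar\tau:\nabla\phi-\frac1N\sum_i\xi_{z_i}(\phi)+O(\delta+L^{18})\\
 &=\int(\bar\tau^{[\ell]}-\bar\tau):\nabla\phi+O(W+\delta+L^{18}).
\end{align*}
The tensor $\bar\tau$ is uniformly Lipschitz by \eqref{cmp1}, so the last integral is $O(\ell)$. As $\bar U-u[\bar g]\in\cV(Z)$, the claim follows from \eqref{delta}.
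\end{proof}

\section{Fluctuation bounds and close encounters}\label{sec:apriori}

In this section the time is fixed. Two inequalities transfer estimates from $\bar F$ to $\tilde F$. For $Y\ge0$ and any event $\mathcal A$,
\begin{equation}\label{transfer}
 \Et Y\le\frac N\alpha\cE+\log\Eb e^Y,\qquad \Et\one_{\mathcal A}\le e^m\,\Pb(\mathcal A).
\end{equation}
For the first, integrate Young's inequality $\tilde hs\le\Gamma(\tilde h)+e^s-1$ with $s=Y-\log\Eb e^Y$, and use $\Gamma(\tilde h)\le\Gamma_m(h)$ and $\Et1\le1$. The second is immediate from $\tilde h\le e^m$, and is the reason for the truncation.

\begin{lemma}[Fluctuations]\label{lem:fluct}
Let $Q=N^{-1}\sum_i|q_i|^2\one_{|q_i|>\Lambda}$. Then
\begin{equation}\label{QW}
 \Et Q+\Et W^2\le C(\cE+L^{18}).
\end{equation}
If $|\eta(z)|\le1+|q|^2$, then
\begin{equation}\label{observable}
 \Et\Bigl|\frac1N\sum_i\eta(z_i)-\int\eta\bar\psi\Bigr|\le CL^{-9}(\cE+L^{18}).
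\end{equation}
\end{lemma}

\begin{proof}
The Gaussian bound \eqref{cmp1} gives $\Eb e^{cNQ}\le(1+Ce^{-c\Lambda^2})^N$ for small $c>0$. It also gives
\[
 \Eb\exp\Bigl(s\Bigl|\sum_i\eta(z_i)-N\int\eta\bar\psi\Bigr|\Bigr)\le2e^{CNs^2}\qquad(0\le s\le c).
\]
The bound on $Q$ follows from \eqref{transfer}. So does \eqref{observable}, with $s=L^9$.

We turn to $W$. The trace and Sobolev inequalities give $\|\phi^{[\ell]}\|_\infty\le C\ell^{-1/2}\|\nabla\phi\|_2$ on $\cH$. Hence
\[
 \|\xi_z\|_{\cH^*}\le\Xi:=C\Lambda L^{-7},\qquad \Eb W\le\Xi N^{-1/2}.
\]
The variance in a fixed direction is much smaller, because the leading forces on the two beads are opposite. Indeed, \eqref{cmp2} gives
\[
 |\xi_z(\phi)|\le C(1+|q|)^2\Bigl(\sum_\pm|\phi^{[\ell]}(X_\pm)|+\int_{-1/2}^{1/2}|\nabla\phi^{[\ell]}(x+sLq)|\,ds\Bigr).
\]
Using \eqref{cmp1} and integrating first in $x$, we find $\int|\xi_z(\phi)|^2\bar\psi\,dz\le C\|\nabla\phi\|_2^2$.

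We use Bousquet's form of Talagrand's inequality \cite{Bousquet}. Let $z_i$ be independent and identically distributed. Let $\Sigma=\sup_\varphi\sum_{i=1}^N\varphi(z_i)$, over a countable family of centered functions with $|\varphi|\le b$ and variance at most $\nu$. Then, for $s>0$,
\[
 \mathbb P\Bigl(\Sigma\ge\E\Sigma+\sqrt{2s(N\nu+2b\,\E\Sigma)}+bs/3\Bigr)\le e^{-s}.
\]
A countable dense subset of the unit ball of $\cH$ gives $\Sigma=NW$, $b=2\Xi$ and $\nu=C$. Since $\Xi^2\le CN^{1/2}$ and $\Xi^2m/N\le C$, we obtain
\[
 \Pb\bigl(NW^2\ge C_1(\Xi^2+s)\bigr)\le e^{-s}\qquad(0<s\le2m).
\]
The variable $Y=\min\{(NW^2/C_1-\Xi^2)_+,2m\}$ therefore satisfies $\Eb e^{Y/2}\le2$ and $\Pb(Y=2m)\le e^{-2m}$. As $W\le2\Xi$, the two inequalities \eqref{transfer} yield
\[
 \Et W^2\le C_1N^{-1}(\Xi^2+\Et Y)+4\Xi^2e^{-m}\le C(\cE+L^{18}).\qedhere
\]
\end{proof}

It remains to control $S$. For $k\in\{1,2,3\}$, let $\pi_k$ delete the $k$th coordinate; indices of coordinates are taken modulo three. The set of beads \emph{blocked} in direction $k$ is
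\[
 \cB_k=\{a:\ |\pi_k(X_a-X_b)|\le\sigma R\text{ for some }b\ne a\}.
\]
For $a\ne b$, write $a\sim_kb$ if
\[
 |\pi_k(X_a-X_b)|\le2\ell\qquad\text{or}\qquad|X_{a,k+1}-X_{b,k+1}|\le\ell^2,
\]
and let $n_{a,k}=\#\{b:a\sim_kb\}$. These objects depend only on the \emph{transverse variables} $(\pi_kx_i,\pi_kq_i)_i$.

\begin{lemma}[Transverse counts]\label{lem:counts}
There is $C_2$ such that the event
\[
 \mathcal G_k=\Bigl\{\#\cB_k\le C_2m,\quad\sum_an_{a,k}^2\le C_2m^3\Bigr\}
\]
satisfies $\Pb(\mathcal G_k^c)\le Ce^{-2m}$.
\end{lemma}

\begin{proof}
By \eqref{cmp1}, each $X_a$ has a bounded density under $\Pb$. Order the beads dumbbell by dumbbell. Call a bead \emph{late} if its projection lies within $\sigma R$ of that of an earlier bead. The projections of the beads which are not late are more than $\sigma R$ apart. By comparison of areas, at most nine of them lie within $\sigma R$ of a given point. Therefore $\#\cB_k\le20J$, where $J$ is the number of dumbbells containing a late bead.

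Given the earlier dumbbells, the next one contains a late bead with probability at most $C(NR^2+R^2/L^2)\le L^{16}$. Hence $\Eb e^J\le e^{2m}$ and $\Pb(J>4m)\le e^{-2m}$.

Next, consider two partitions of the transverse torus. The first consists of equal squares with side in $[2\ell,4\ell]$. The second consists of equal strips in the coordinate $k+1$, with width in $[\ell^2,2\ell^2]$. Fix one partition and one sign, and let $N_D$ be the number of beads of that sign projected into the cell $D$. These $N$ beads are independent, and each cell has probability at most $p=C\ell^2$. For a family $\mathcal S$ of cells,
\[
 \Eb\exp\sum_{D\in\mathcal S}(N_D-3Np)\le e^{(e-4)Np\#\mathcal S}\le e^{-Np\#\mathcal S}.
\]
There are at most $\ell^{-2}$ cells, and $Np\ge cL^{-8}$. Summing over $\mathcal S$, we get
\[
 \Eb\exp\sum_D(N_D-3Np)_+\le(1+e^{-Np})^{\ell^{-2}}\le2.
\]
Thus $\sum_D(N_D-3Np)_+\le2m$ outside an event of probability $2e^{-2m}$. In that case, separating the cells with $N_D\le6Np$ from the others gives
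\[
 \sum_DN_D^3\le N(6Np)^2+(4m)^3\le Cm^3,
\]
because $N^3\ell^4=m^3$. If $a\sim_kb$, then $a$ and $b$ lie in equal or adjacent cells of one of the partitions. By Young's inequality, $\sum_an_{a,k}^2$ is at most a constant times the sum of $N_D^3$ over the cells, the two partitions and the two signs.
\end{proof}

For $s\in\R/\mathbb Z$, let $|s|$ be the distance to $0$, and define
\[
 \kappa(s)=\frac1{R+|s|},\qquad
 K_k=\frac1{N^2}\sum_{a\sim_kb}\kappa(X_{a,k}-X_{b,k}),\qquad K=K_1+K_2+K_3.
\]
This quantity controls both kinds of close encounters. On $\Omega_N$,
\begin{equation}\label{SK}
 S\le CK,\qquad \frac1N\sum_k\#\cB_k\le CL^{-2}K.
\end{equation}
The first bound holds because $R+|X_{a,k}-X_{b,k}|\le2|X_a-X_b|$. For the second, let $a\in\cB_{k-1}$. Some $b\ne a$ is within $\sigma R$ of $a$ in both coordinates $k$ and $k+1$. Then $a\sim_kb$ and $\kappa(X_{a,k}-X_{b,k})\ge c/R$. Hence $\#\cB_{k-1}\le CRN^2K_k$.

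\begin{proposition}[Virial estimate for close encounters]\label{prop:virial}
For almost every $t$,
\[
 L^{-4}\,\Et K\le CL^{18}(1+\cE+\cD).
\]
\end{proposition}

\begin{proof}
Let $\bar\kappa=\int_0^1\kappa\le C\Lambda$. Let $\varpi$ be the odd periodic function with $\varpi'=\kappa-\bar\kappa$, so that $|\varpi|\le\bar\kappa$. Fix $k$, and fix transverse variables in $\mathcal G_k$. We work on the slice described by the remaining variables $(x_{i,k},q_{i,k})_i$. The sets
\[
 J_a=\begin{cases}\cB_k,&a\in\cB_k,\\ \{b:a\sim_kb\},&a\notin\cB_k,\end{cases}
\]
are constant on this slice, and $\sum_a(\#J_a)^2\le Cm^3$. Consider the bounded Lipschitz vector field
\[
 Y=\sum_aY_a\partial_{a,k},\qquad Y_a=\sum_{b\in J_a}\varpi(X_{a,k}-X_{b,k}).
\]
If $a\sim_kb$, then $b\in J_a$ or $a\in J_b$. Also $\sum_a\#J_a\le CN^{1/2}m^{3/2}$. Therefore
\begin{equation}\label{divY}
 \diver Y=\sum_a\partial_{a,k}Y_a\ge\tfrac12N^2K_k-C\Lambda N^{1/2}m^{3/2},\qquad
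 \sum_aY_a^2\le C\Lambda^2m^3.
\end{equation}

We claim that $Y$ does not bring nearly touching beads closer. For blocked $a$, we have $Y_a=v(X_{a,k})$, where $v(s)=\sum_{b\in\cB_k}\varpi(s-X_{b,k})$. Suppose that $a$ and $a'$ are blocked and $|X_a-X_{a'}|\le2\sigma R$. On the short arc between $X_{a,k}$ and $X_{a',k}$,
\[
 v'(s)\ge\kappa(s-X_{a,k})-\bar\kappa\,\#\cB_k\ge\frac1{(1+2\sigma)R}-C\Lambda m>0,
\]
since $\Lambda mR\le C\Lambda L^{14}$. Hence the derivative of $|X_a-X_{a'}|$ along $Y$ is nonnegative.

Now let
\[
 \zeta_\varepsilon=\min\Bigl\{1,\ \varepsilon^{-1}\bigl(\min_{a\ne b}|X_a-X_b|-\sigma R\bigr)_+\Bigr\}.
\]
For small $\varepsilon$, depending on the slice, any two beads at distance less than $\sigma R+\varepsilon$ are both blocked. Thus $Y\zeta_\varepsilon\ge0$ almost everywhere. On almost every slice, $\zeta_\varepsilon\tilde F$ belongs to $W^{1,1}$, and integration by parts gives
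\[
 \int\zeta_\varepsilon\tilde F\diver Y
 =-\int\tilde F\,Y\zeta_\varepsilon-\int\zeta_\varepsilon\,Y\tilde F
 \le C\Lambda m^{3/2}\int|\nabla_X\tilde F|.
\]
Let $\varepsilon\to0$, and then integrate over the transverse variables in $\mathcal G_k$. Since $(m/N)^{3/2}=L^{24}$, \eqref{divY} and the Cauchy--Schwarz inequality yield
\[
 \Et[\one_{\mathcal G_k}K_k]\le C\Lambda L^{24}\Bigl(1+\bigl(N^{-1}\Et|\nabla_X\log\tilde F|^2\bigr)^{1/2}\Bigr).
\]
By the bound $M\ge cR^{-1}I$, \eqref{basic} and \eqref{QW},
\[
 N^{-1}\Et|\nabla_X\log\tilde F|^2\le CNR\,\cD+CL^{-2}(\Lambda^2+\Et Q)\le CL^{-2}(\Lambda^2+\cE+\cD).
\]
It follows that $\Et[\one_{\mathcal G_k}K_k]\le C\Lambda^2L^{23}(1+\cE+\cD)$. Finally, $K_k\le4/R$ everywhere. By \eqref{transfer} and Lemma~\ref{lem:counts}, the complement of $\mathcal G_k$ contributes at most $CR^{-1}e^{-m}$. Summing over $k$ and using $\Lambda^2L\le C$ completes the proof.
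\end{proof}

\section{Relative energy and proof of the main theorem}\label{sec:relative}

\begin{lemma}[Relative free-energy identity]\label{lem:identity}
We have $\cD\in L^1(0,T)$ and, for every $t\in[0,T]$,
\begin{equation}\label{identity}
 \cE(t)+\int_0^t\cD=\cE(0)+\int_0^t\Et\Bigl[V[\bar g]\cdot y-\frac\alpha N\partial_t\log\bar F\Bigr].
\end{equation}
\end{lemma}

\begin{proof}
For fixed $N$, the function $\bar F/\mu_N$ is bounded above and below and has bounded first derivatives. Thus $h$ has the same regularity as $G$. The flux in \eqref{weak} can be written as
\[
 \Bigl(GV[0]-\frac\alpha NM\nabla_XG\Bigr)\mu_N=\Bigl(hV[\bar g]-\frac\alpha NM\nabla_Xh\Bigr)\bar F.
\]
Let $h_\varepsilon=h+\varepsilon$. The function $\Gamma_m'(s)=\log\min(s,e^m)$ is Lipschitz on $[\varepsilon,\infty)$, so $\Gamma_m'(h_\varepsilon)$ is an admissible test function. The chain rule, justified by mollification in time, gives
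\begin{align*}
 \frac d{dt}\Eb\,\Gamma_m(h_\varepsilon)
 ={}&\int_{\Omega_N}\frac{\one_{h_\varepsilon<e^m}}{h_\varepsilon}
 \Bigl(hV[\bar g]-\frac\alpha NM\nabla_Xh\Bigr)\cdot\nabla_Xh\,\bar F\\
 &+\int\bigl(\Gamma_m(h_\varepsilon)-h\Gamma_m'(h_\varepsilon)\bigr)\partial_t\bar F.
\end{align*}
The last integral is over the whole product space. Integrate in time and let $\varepsilon\to0$. The term containing $M$ converges monotonically. The others converge by dominated convergence, since $V[\bar g]$ is bounded for fixed $N$. It remains to use $\Gamma_m(h)-h\Gamma_m'(h)=1-\tilde h$ and $\int\partial_t\bar F=0$.
\end{proof}

\begin{proposition}[Closed relative-energy inequality]\label{prop:closed}
For every $t\in[0,T]$,
\begin{equation}\label{closed}
 \cE(t)+\frac14\int_0^t\cD\le\cE(0)+C\int_0^t(\cE+L^{18}).
\end{equation}
\end{proposition}

\begin{proof}
We stop each bead in the directions in which it is blocked, by setting
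\[
 \hat v_{a,k}=\one_{a\notin\cB_k}\,\bar v_{a,k}.
\]
The indicator is constant along the integral lines of $\partial_{a,k}$. If it equals one, the bead $a$ stays at distance larger than $\sigma R$ from all other beads along the whole line. Such a line lies entirely inside or entirely outside $\Omega_N$. We may therefore integrate by parts without boundary terms:
\[
 \Et[\hat v\cdot y]=-\frac\alpha N\int\tilde h\sum_k\sum_{a\notin\cB_k}\partial_{a,k}(\bar F\bar v_{a,k}).
\]
Since $\partial_t\bar F+\sum_a\nabla_a\cdot(\bar F\bar v_a)=\bar F\sum_ir(z_i)$, we obtain
\[
 \Et\Bigl[\hat v\cdot y-\frac\alpha N\partial_t\log\bar F\Bigr]
 =\frac\alpha N\Et\Bigl[-\sum_ir(z_i)+\sum_k\sum_{a\in\cB_k}\frac{\partial_{a,k}(\bar F\bar v_{a,k})}{\bar F}\Bigr].
\]
By \eqref{basic}, the term with $a=(i,\pm)$ in the double sum is at most $C(L^{-2}+|q_i|^2\one_{|q_i|>\Lambda})$ in absolute value. Hence \eqref{cmp4} and \eqref{SK} give
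\begin{equation}\label{first}
 \Et\Bigl[\hat v\cdot y-\frac\alpha N\partial_t\log\bar F\Bigr]\le C\,\Et[Q+L^{-4}K]+CL^{18}.
\end{equation}

The remaining vector $V[\bar g]-\hat v$ consists of the bead velocities of
\[
 \phi=u[\bar g]-\bar U+\phi_{\bar v-\hat v}\in\cV(Z),
\]
because $\bar U(X_a)=\bar v_a$. By \eqref{extension}, \eqref{basic} and \eqref{SK},
\[
 \|\nabla\phi_{\bar v-\hat v}\|_2^2\le CR\sum_k\#\cB_k\le CL^{-4}K.
\]
Together with \eqref{duality} and Lemma~\ref{lem:residual}, this yields
\begin{equation}\label{second}
 \Et[(V[\bar g]-\hat v)\cdot y]\le\tfrac12\cD+C\,\Et[W^2+L^{-4}K]+CL^{18}.
\end{equation}
Add \eqref{first} and \eqref{second}, and apply Lemma~\ref{lem:fluct} and Proposition~\ref{prop:virial}. The integrand on the right of \eqref{identity} is at most $(\frac12+CL^{18})\cD+C(\cE+L^{18})$. For large $N$, this proves \eqref{closed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
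As in Lemma~\ref{lem:fluct}, the entropy inequality relative to $\psi(0)^{\otimes N}$ and \eqref{data} give $\E_0Q\le CL^{18}$. Since $\Gamma_m\le\Gamma$, it follows from \eqref{data} and \eqref{cmp4} that $\cE(0)\le CL^{18}$. Gronwall's inequality in \eqref{closed} gives
\begin{equation}\label{final}
 \sup_{[0,T]}\cE+\int_0^T\cD\le CL^{18}.
\end{equation}
Set $\cO_t=\{0<h(t)\le e^m\}$. For $s\ge e^m$ we have $\Gamma_m(s)\ge(m-1)s$. Therefore
\[
 1-\Et1\le\mathbb P_t(\cO_t^c)\le\frac{N\cE}{\alpha(m-1)}\le CL^2.
\]

The symmetric probability density $\hat F=\tilde F/\Et1$ thus satisfies $\|\hat F-F_N\|_1\le CL^2$. Moreover, $\Eb[\tilde h\log\tilde h]\le\Eb\Gamma(\tilde h)\le N\cE/\alpha$, so
\[
 \int\hat F\log(\hat F/\bar F)\le C(NL^{18}+1)\le CNL^{18}.
\]
Relative entropy with respect to a product measure is superadditive. Applying this to $\lfloor N/n\rfloor$ blocks of $n$ dumbbells and using Pinsker's inequality, we get $\|\hat F^{(n)}-\bar\psi^{\otimes n}\|_1\le Cn^{1/2}L^9$. With \eqref{cmp1}, this proves \eqref{chaos}.

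On $\cO_t$ we have $F_N=\tilde F$. Hence \eqref{stress} follows from \eqref{observable}, \eqref{final} and \eqref{cmp1}.

Finally, $g-\bar g=-y$ almost everywhere on $\cO_t$, so $\|\nabla(u_N-u[\bar g])\|_2^2=y\cdot My$ there. Lemma~\ref{lem:residual}, Lemma~\ref{lem:fluct}, Proposition~\ref{prop:virial} and \eqref{final} give the corrected energy estimate
\begin{equation}\label{corrected}
 \int_0^T\E_t\Bigl[\one_{\cO_t}\bigl(\|\nabla(u_N-\bar U)\|_2^2+\delta^2\bigr)\Bigr]dt\le CL^{18},
\end{equation}
with $\delta$ as in \eqref{delta}. By Poincar\'e's inequality, \eqref{res1} and \eqref{cmp1},
\[
 \|u_N-u\|_2\le C\bigl(\|\nabla(u_N-\bar U)\|_2+\delta+L^2\bigr).
\]
This proves \eqref{velocity}.
\end{proof}

\section{Dissipation limit}\label{sec:dissipation}

Smooth solutions of \eqref{OB} satisfy the free-energy balance \cite{HL}
\[
 \frac d{dt}\,\frac\alpha2\int_{\T}(\operatorname{tr}A-\log\det A)+\|\nabla u\|_2^2+\Pi=\int_{\T}f\cdot u,\qquad
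 \Pi=\frac\alpha{2\lambda}\int_{\T}\operatorname{tr}(A+A^{-1}-2I).
\]
The term $\Pi$ is the limit of the viscous dissipation around the beads. It is the counterpart of the Brinkman dissipation in \cite{PW}.

\begin{corollary}[Viscous origin of the relaxation term]
Under the assumptions of Theorem~\ref{thm:main},
\[
 \int_0^T\E_t\Bigl[\one_{\cO_t}\bigl|\,\|\nabla(u_N-u)\|_2^2-\Pi(t)\bigr|\Bigr]dt\le CL^2.
\]
In particular, the velocity gradients do not converge strongly unless $A\equiv I$.
\end{corollary}

\begin{proof}
By \eqref{scaling},
\[
 \Pi_N:=\frac{|\bar g|^2}{6\pi R}=\frac1N\sum_i\eta(z_i),\qquad
 \eta=\frac\alpha{2\lambda}|\nabla_q\bar\theta|^2+\frac{\alpha L^2}{8\lambda}|\nabla_x\bar\theta|^2.
\]
The function $\eta$ vanishes for $|q|\ge2\Lambda$, so \eqref{cmp2} gives $0\le\eta\le C(1+|q|^2)$. We also have $\int|(I-A^{-1})q|^2\psi\,dq=\operatorname{tr}(A+A^{-1}-2I)$. Thus $\int\eta\bar\psi=\Pi+O(L^2)$ by \eqref{cmp1} and \eqref{cmp3}. From \eqref{observable} and \eqref{final}, we deduce $\Et|\Pi_N-\Pi|\le CL^2$.

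Let $d=\bigl|\|\nabla(u_N-u)\|_2-\Pi_N^{1/2}\bigr|$. By \eqref{res1}, \eqref{cmp1} and \eqref{corrected}, we have $\int_0^T\E_t[\one_{\cO_t}d^2]\,dt\le CL^4$. The result follows from $\bigl|\|\nabla(u_N-u)\|_2^2-\Pi_N\bigr|\le d^2+2d\,\Pi_N^{1/2}$ and the Cauchy--Schwarz inequality.
\end{proof}

\appendix
\section{Comparison fields of high order}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
For a solenoidal field $v$ and a function $\theta$, set $\Psi=e^\theta\mu$ and $v_\pm=v(X_\pm)-\frac{L^2}{4\lambda}\nabla_\pm\theta$. A direct computation gives
\begin{equation}\label{conservative}
 \partial_t\Psi+\sum_\pm\nabla_\pm\cdot(\Psi v_\pm)=\Psi\,\mathscr P_L(\theta,v),
\end{equation}
where
\begin{align*}
 \mathscr P_L(\theta,v)={}&\partial_t\theta+\frac{v(X_+)+v(X_-)}2\cdot\nabla_x\theta
 +\frac{v(X_+)-v(X_-)}L\cdot(\nabla_q\theta-q)\\
 &-\frac1{2\lambda}\bigl(\Delta_q\theta+|\nabla_q\theta|^2-q\cdot\nabla_q\theta\bigr)
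 -\frac{L^2}{8\lambda}\bigl(\Delta_x\theta+|\nabla_x\theta|^2\bigr).
\end{align*}
Both $\mathscr P_L$ and $\tau_L$ extend smoothly to $L=0$ and are even in $L$. We look for
\[
 \Theta=\sum_{j=0}^9L^{2j}\theta_j,\qquad \bar u=\sum_{j=0}^9L^{2j}u_j,
\]
where $u_j(t)\in\cH$ and $\theta_j$ is a polynomial in $q$. All coefficients will be smooth on $[0,T]\times\T$ and independent of $L$.

Take $u_0=u$ and $\theta_0=\log(\psi/\mu)$, so that $\nabla_q\theta_0=(I-A^{-1})q$. The equation $\mathscr P_0(\theta_0,u)=0$ reads
\[
 \partial_t\psi+u\cdot\nabla_x\psi+\diver_q\bigl((\nabla u)q\,\psi\bigr)=\frac1{2\lambda}\diver_q(\nabla_q\psi+q\psi).
\]
The Fourier transform of $\psi$ in $q$ is $e^{-k\cdot Ak/2}$. Substituting it shows that this equation is equivalent to the second equation in \eqref{OB}. Also $\tau_0[\psi]=\alpha A$.

Let $\sum_{j=0}^9L^{2j}P_j$ be the Taylor polynomial in $L$ of $\exp(\Theta-\theta_0)$, and set $\psi^\sharp=\psi\sum_{j=0}^9L^{2j}P_j$. Then $P_0=1$, and $P_j-\theta_j$ is a polynomial in $\theta_1,\dots,\theta_{j-1}$ for $j\ge1$. We require that the Taylor coefficients up to order $L^{18}$ vanish in $\mathscr P_L(\Theta,\bar u)$, and vanish modulo gradients in $-\Delta\bar u-f-\diver\tau_L[\psi^\sharp]$. At order $L^{2j}$, $j\ge1$, this is the linear system
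\begin{equation}\label{linear}
\left\{
\begin{aligned}
 &\mathscr L\theta_j+u_j\cdot\nabla_x\theta_0-(\nabla u_j)q\cdot A^{-1}q=H_j,\\
 &-\Delta u_j+\nabla p_j=\diver\Bigl(\alpha\int q\otimes q\,\theta_j\psi\,dq+T_j\Bigr),\qquad\diver u_j=0,
\end{aligned}
\right.
\end{equation}
with
\[
 \mathscr L=\partial_t+u\cdot\nabla_x+(\nabla u)q\cdot\nabla_q
 -\frac1{2\lambda}\bigl(\Delta_q+(I-2A^{-1})q\cdot\nabla_q\bigr).
\]
Here $H_j$ is a polynomial in $q$ with smooth coefficients, and $T_j$ is a smooth tensor. Both are determined by the terms of lower order.

The operator $\mathscr L$ does not raise the degree in $q$. Let $\mathbf c$ be the coefficient vector of a polynomial $\theta_j$ of degree at most $\max(2,\deg H_j)$. After elimination of $u_j$, system \eqref{linear} has the form
\[
 \partial_t\mathbf c+u\cdot\nabla_x\mathbf c=\mathscr A(t)\mathbf c+\mathbf s,
\]
with smooth $\mathbf s$. The operator $\mathscr A(t)$ is bounded on every $H^s(\T)$ and smooth in $t$, since the Stokes map from stress to velocity gradient has order zero. Duhamel's formula for the transport operator and Picard iteration give a solution on all of $[0,T]$ with $\mathbf c(0)=0$. It lies in every $H^s$, and the equation gives smoothness in time. This determines $\theta_j$ and $u_j$ by induction.

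Taylor's formula now yields
\begin{equation}\label{taylor}
 |\mathscr P_L(\Theta,\bar u)|\le CL^{20}(1+|q|)^C,\qquad
 \|-\Delta\bar u-f-\diver\tau_L[\psi^\sharp]\|_{\cH^*}\le CL^{20}.
\end{equation}
For the second bound we use that every $x$-derivative of $\psi^\sharp$ has a uniform Gaussian bound in $q$.

Choose a smooth $\chi:\R^3\to[0,1]$ which equals one for $|q|\le1$ and vanishes for $|q|\ge2$. Define
\[
 \theta^\flat=\chi(q/\Lambda)\Theta,\qquad \psi^\flat=e^{\theta^\flat}\mu,\qquad
 \mathfrak z(t)=\int\psi^\flat\,dz,\qquad \bar\theta=\theta^\flat-\log\mathfrak z.
\]
On $|q|\le2\Lambda$, the difference $\Theta-\theta_0$ and each of its derivatives are $O(L^2(1+|q|)^C)=o(1)$. This gives \eqref{cmp2}, \eqref{cmp3} and $|\partial_t\theta^\flat|\le C(1+|q|)^2$. Up to a bounded term, $\log\psi^\flat$ is a convex combination of $\log\psi$ and $\log\mu$. Hence $\psi^\flat+|\nabla_x\psi^\flat|\le Ce^{-c|q|^2}$. After decreasing $c$, we also have
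\begin{equation}\label{flat}
 |\psi^\flat-\psi^\sharp|\le CL^{20}e^{-c|q|^2}.
\end{equation}
For $|q|\le\Lambda$, this is Taylor's formula for the exponential. For $|q|>\Lambda$, each of the two functions separately satisfies the bound.

By \eqref{taylor} on $|q|\le\Lambda$, and by the derivative bounds on $|q|>\Lambda$,
\[
 |\mathscr P_L(\theta^\flat,\bar u)|\le CL^{19}+C|q|^2\one_{|q|>\Lambda}.
\]
Here we used $|\bar u(X_+)-\bar u(X_-)|\le CL|q|$ and $L^2|\nabla_x\theta^\flat|^2\le CL^2\Lambda^4\le C$. Integrating \eqref{conservative} gives $|\mathfrak z'|\le CL^{19}$. Since $\Theta(0)=\theta_0(0)$, we have $\mathfrak z(0)=1+O(e^{-c\Lambda^2})$, and therefore $\mathfrak z=1+O(L^{19})$.

Finally,
\[
 r=\mathscr P_L(\theta^\flat,\bar u)-\mathfrak z'/\mathfrak z,\qquad
 \log(\psi(0)/\bar\psi(0))=(1-\chi(q/\Lambda))\theta_0(0)+\log\mathfrak z(0),
\]
which proves \eqref{cmp4}. Estimates \eqref{cmp1} and \eqref{cmp5} follow from \eqref{taylor}, \eqref{flat} and the definitions of $\bar u$ and $\psi^\sharp$.
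\end{proof}

\section{Global microscopic weak solutions}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
Fix $N$. For $\phi\in\cV(Z)$, the value $\phi(X_a)$ is the average of $\phi$ over $B_a$. Sobolev's inequality gives $|\phi(X_a)|\le CR^{-1/2}\|\nabla\phi\|_2$. Hence $M$ and $V[0]$ are bounded on $\Omega_N$. They are continuous in $Z$, since nearby configurations are related by volume-preserving diffeomorphisms close to the identity which translate each bead. By Proposition~\ref{prop:restriction}, $M$ is uniformly positive definite.

The bilinear form
\[
 (G,\Phi)\longmapsto\int_{\Omega_N}\Bigl(\frac\alpha NM\nabla_XG-GV[0]\Bigr)\cdot\nabla_X\Phi\,\mu_N
\]
is therefore bounded on $H^1(\Omega_N,\mu_N)$, and becomes coercive after adding a multiple of the $L^2$ scalar product. The variational existence theorem for linear parabolic equations \cite[Chapter~3]{LM} gives a unique solution in the class of Definition~\ref{def:weak}. No regularity of $\partial\Omega_N$ is required. Testing by the negative part of $G$ and applying Gronwall's inequality gives $G\ge0$. The test function $\Phi=1$ gives conservation of mass. Symmetry follows from uniqueness.
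\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Allaire} G.~Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes. I, \emph{Arch. Ration. Mech. Anal.} \textbf{113} (1991), 209--259.
\bibitem{BS} J.~W.~Barrett and E.~S\"uli, Existence of global weak solutions to the kinetic Hookean dumbbell model for incompressible dilute polymeric fluids, \emph{Nonlinear Anal. Real World Appl.} \textbf{39} (2018), 362--395.
\bibitem{BCAH} R.~B.~Bird, C.~F.~Curtiss, R.~C.~Armstrong and O.~Hassager, \emph{Dynamics of Polymeric Liquids. Vol.~2: Kinetic Theory}, 2nd ed., Wiley, 1987.
\bibitem{Bousquet} O.~Bousquet, A Bennett concentration inequality and its application to suprema of empirical processes, \emph{C. R. Math. Acad. Sci. Paris} \textbf{334} (2002), 495--500.
\bibitem{BM} J.~F.~Brady and J.~F.~Morris, Microstructure of strongly sheared suspensions and its impact on rheology and diffusion, \emph{J. Fluid Mech.} \textbf{348} (1997), 103--139.
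\bibitem{Caflisch} R.~E.~Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, \emph{Comm. Pure Appl. Math.} \textbf{33} (1980), 651--666.
\bibitem{DGR} L.~Desvillettes, F.~Golse and V.~Ricci, The mean-field limit for solid particles in a Navier--Stokes flow, \emph{J. Stat. Phys.} \textbf{131} (2008), 941--967.
\bibitem{DE} M.~Doi and S.~F.~Edwards, \emph{The Theory of Polymer Dynamics}, Oxford University Press, 1986.
\bibitem{Duerinckx} M.~Duerinckx, Semi-dilute rheology of particle suspensions: derivation of Doi-type models, arXiv preprint (2023).
\bibitem{FHM} N.~Fournier, M.~Hauray and S.~Mischler, Propagation of chaos for the 2D viscous vortex model, \emph{J. Eur. Math. Soc.} \textbf{16} (2014), 1423--1466.
\bibitem{Galdi} G.~P.~Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{GOPR} L.~Gouden\`ege, C.~Olivera, G.~Planas and A.~Richard, Quantitative approximation of the Vlasov(-Fokker--Planck)--Navier--Stokes system by stochastic particle systems, arXiv:2604.18871 (2026).
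\bibitem{Hoefer18} R.~M.~H\"ofer, Sedimentation of inertialess particles in Stokes flows, \emph{Comm. Math. Phys.} \textbf{360} (2018), 55--101.
\bibitem{Hoefer23} R.~M.~H\"ofer, Homogenization of the Navier--Stokes equations in perforated domains in the inviscid limit, \emph{Nonlinearity} \textbf{36} (2023), 6020--6047.
\bibitem{HLM} R.~M.~H\"ofer, M.~Leocata and A.~Mecherbet, Derivation of the viscoelastic stress in Stokes flows induced by nonspherical Brownian rigid particles through homogenization, \emph{Pure Appl. Anal.} \textbf{5} (2023), 409--460.
\bibitem{HMS24} R.~M.~H\"ofer, A.~Mecherbet and R.~Schubert, Non-existence of mean-field models for particle orientations in suspensions, \emph{J. Nonlinear Sci.} \textbf{34} (2024).
\bibitem{HMS25} R.~M.~H\"ofer, A.~Mecherbet and R.~Schubert, Derivation of the monokinetic Vlasov--Stokes equations, arXiv:2511.14612 (2025).
\bibitem{HL} D.~Hu and T.~Leli\`evre, New entropy estimates for the Oldroyd-B model and related models, \emph{Commun. Math. Sci.} \textbf{5} (2007), 909--916.
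\bibitem{JW} P.-E.~Jabin and Z.~Wang, Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels, \emph{Invent. Math.} \textbf{214} (2018), 523--591.
\bibitem{JLL} B.~Jourdain, T.~Leli\`evre and C.~Le~Bris, Numerical analysis of micro--macro simulations of polymeric fluid flows: a simple case, \emph{Math. Models Methods Appl. Sci.} \textbf{12} (2002), 1205--1243.
\bibitem{KMT} R.~Kupferman, C.~Mangoubi and E.~S.~Titi, A Beale--Kato--Majda breakdown criterion for an Oldroyd-B fluid in the creeping flow regime, \emph{Commun. Math. Sci.} \textbf{6} (2008), 235--256.
\bibitem{LM} J.-L.~Lions and E.~Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications. Vol.~I}, Springer, 1972.
\bibitem{Mecherbet} A.~Mecherbet, Sedimentation of particles in Stokes flow, \emph{Kinet. Relat. Models} \textbf{12} (2019), 995--1044.
\bibitem{Oldroyd} J.~G.~Oldroyd, On the formulation of rheological equations of state, \emph{Proc. Roy. Soc. London Ser. A} \textbf{200} (1950), 523--541.
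\bibitem{PW} J.~Pan and L.~Wang, Quantitative critical homogenization of a three-dimensional non-homogeneous thermoviscous fluid in perforated domains, arXiv:2609.30034 (2026).
\bibitem{PV} F.~Planchon and L.~Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{42} (2009), 261--290.
\bibitem{Yau} H.-T.~Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} \textbf{22} (1991), 63--80.
\end{thebibliography}
\end{document}
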